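\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\QED}{{\hfill$\Box$\medskip}}
\newcommand{\re}{{\mathbb R}}
\newcommand{\co}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Isoperimetric regions in rank one symmetric spaces]
{Isoperimetric regions in non-compact rank one symmetric spaces
and Yamabe constants at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isoperimetric regions of the complex, quaternionic
and octonionic hyperbolic spaces are the geodesic balls, as
conjectured by Gromov and Ros. By symmetrizing slice by slice we bound
the area of large regions in terms of the Yamabe constant of the
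boundary at infinity. An integral formula for hypersurfaces then
carries the bound to every volume.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete Riemannian manifold of infinite volume. Its
{\it isoperimetric function} is
$$I(v)=\inf \{ \Vol(\partial U) : U\subset X,\ \Vol(U)=v \},
\qquad v>0,$$
where $\Vol(\partial U)$ means the perimeter of $U$ if the boundary is
not smooth. A set which attains the infimum is an {\it isoperimetric
region}. In Euclidean space and in real hyperbolic space these regions
are the geodesic balls \cite{Schmidt}, as one can show by reflecting
in totally geodesic hypersurfaces.

The other non-compact symmetric spaces of rank one have no such
hypersurfaces. They are the hyperbolic spaces $X=\K H^n$, $n\geq 2$,
over the complex numbers, the quaternions and (for $n=2$) the
octonions. From now on $X$ is one of them, with sectional curvatures
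filling the interval $[-4,-1]$. We put
$$k=\dim_{\re}\K -1,\qquad m=(k+1)(n-1),\qquad Q=m+2k ,$$
so that $\dim X=m+k+1$ and $m\geq 2$. We write $\omega$ for the volume
of the unit sphere $S^{m+k}$. The geodesic sphere of radius $r$ has
area and mean curvature
$$a(r)=\omega \sinh^{m+k}(r)\cosh^k (r),\qquad
h(r)=\frac{a'(r)}{a(r)}=(m+k)\coth r+k\tanh r ,$$
and it encloses the volume $b(r)=\int_0^r a$.

The statement that geodesic balls in $X$ are isoperimetric is known as
the Gromov--Ros conjecture (see \cite{Gromov, Ros, Silini1}).
J. L. Barbosa, M. do Carmo and J. Eschenburg \cite{BCE} showed that
geodesic spheres are stable. The closest results we know of are due to
L. Silini. He proved that balls are optimal among sets with Hopf
symmetry about a point \cite{Silini1}, and also among their small
$C^1$ perturbations and among all sets of small volume \cite{Silini2}.
To our knowledge the conjecture has not been established for any of
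these spaces. One difficulty is that their geodesic spheres are not
umbilic, so the usual comparison arguments based on a curvature bound
are not sharp.

\vspace{.3cm}

A related work is the article \cite{Petean} by J. Petean, which
ties the isoperimetric problem in a cone to a Yamabe constant.
Following the product theorem of A. Ros \cite{Ros}, he replaces each
slice of a region by a model set of the same measure. In this way he
finds the isoperimetric function of a spherical cone, and from it the
Yamabe constant of the cylinder over a positive Einstein manifold. We
also symmetrize slices in a cone, but our argument runs in the
opposite direction, since for us the Yamabe constant is the known
quantity.

Seen from a point at infinity, $X$ is a cone over a nilpotent group
$G$, which is the Heisenberg group when $\K=\co$. If $\nabla$ denotes
the horizontal gradient, the {\it Yamabe constant} of $G$ is
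$$Y(G)=\inf_{\psi\in C_0^{\infty}(G)}
\frac{\int_G |\nabla \psi|^2}{\|\psi\|_q^2},\qquad q=\frac{2Q}{Q-2}.$$
It was computed by D. Jerison and J. M. Lee \cite{JL} in the complex
case, by S. Ivanov, I. Minchev and D. Vassilev \cite{IMV} in the
quaternionic case, and by M. Christ, H. Liu and A. Zhang \cite{CLZ} in
the octonionic case. With the normalizations of Section 2 its value is
\begin{equation}\label{Y}
Y(G)=\frac{m(Q-2)}{4}\ \omega^{2/Q}.
\end{equation}
Symmetrizing along the rays of the cone we will obtain:

\begin{Theorem}
There is a constant $C=C(X)$ such that every bounded open set
$U\subset X$ with smooth boundary and volume $v$ satisfies
$$\Vol(\partial U)\ \geq\ Qv+\frac{2\,Y(G)}{(Q-2)^2}\,
(Qv)^{1-\frac2Q}-C\,v^{(1-\frac1Q)(1-\frac2Q)} .$$
\end{Theorem}

For conformally compact Einstein manifolds, the relation between this
difference of area and volume and the Yamabe functional at infinity
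appears in the work of E. Witten and S.-T. Yau \cite{WY}. In that
setting the Yamabe constant is also known to control volumes
\cite{LQS}.

By (\ref{Y}), the first two terms in Theorem 1.1 agree with the
expansion of the area of a large geodesic sphere. To pass from large
volumes to all volumes we show that $I$ satisfies a second order
differential inequality, with equality for balls. The main point is
that a closed hypersurface of constant mean curvature $h(r)$ has a
second fundamental form which is, in quadratic mean, at least as large
as that of the sphere of radius $r$. This leads to our main result.

\begin{Theorem}
Let $X$ be a complex, quaternionic or octonionic hyperbolic space. If
$U\subset X$ has finite perimeter and $\Vol(U)=b(r)$, then
$$\Vol(\partial U)\geq a(r).$$
Equality holds if and only if $U$ is a geodesic ball, up to a set of
measure zero.
\end{Theorem}

For instance, in $\co H^n$ a set of volume $v$ satisfies
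$$\Vol(\partial U)^2\ \geq\ 4n^2\left( v^2+
\frac{\pi}{(n!)^{1/n}}\ v^{2-\frac1n}\right) .$$

\vspace{.2cm}

With Theorem 1.2 one can symmetrize functions on $X$, as is done in
\cite{Petean} on spherical cones.

\begin{Corollary}
Let $f\in C_0^{\infty}(X)$ be non-negative and let $f_*$ be the radial
non-increasing function with the same distribution. Then
$\int_X|\nabla f_*|^2\leq\int_X|\nabla f|^2$. In particular, geodesic
balls minimize the first Dirichlet eigenvalue among bounded domains of
given volume.
\end{Corollary}

We also obtain the Wehrl-type entropy inequality for $SU(n,1)$, a
question which comes from the work of E. Lieb and J. P. Solovej
\cite{LS}. The case $n=1$ is a theorem of A. Kulikov \cite{Kulikov},
and X. Li and G. Su \cite{LiSu} observed that his method extends to
higher dimensions if balls are isoperimetric. Identify $\co H^n$ with
the unit ball of $\co^n$, with volume element
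$dvol=(1-|z|^2)^{-n-1}dz$.

\begin{Corollary}
Let $p>0$, $\alpha>n$ and let $F$ be holomorphic on the unit ball. Put
$u_0=(1-|z|^2)^{\alpha}$ and $u=|F|^pu_0$, and assume that
$\int u\ dvol=\int u_0\ dvol$. Then
$$\int\Phi(u)\ dvol\ \leq\ \int\Phi(u_0)\ dvol$$
for every convex $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$.
\end{Corollary}

\section{Large regions and the Yamabe constant of $G$}

We begin with the description of $X$ in horospherical coordinates (see
\cite{BTV}, where the metric is four times ours). There are
anticommuting orthogonal complex structures $J_1,\dots,J_k$ on $\re^m$
such that $G=\re^m\times\re^k$, with coordinates $(x,z)$, has the
left-invariant frame
$$V_i=\frac{\partial}{\partial x_i}+\sum_{l=1}^k (J_lx)_i\,
\frac{\partial}{\partial z_l}\quad (1\leq i\leq m),\qquad
\frac{\partial}{\partial z_l}\quad (1\leq l\leq k).$$
The space $X$ is $G\times\re$, with the metric for which $\partial_t$,
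$e^{-t}V_i$, $e^{-2t}\partial/\partial z_l$ are orthonormal. Its
volume element is $e^{Qt}\,dy\,dt$, where $dy$ is Lebesgue measure on
$G$. Hence
\begin{equation}\label{div}
\dv\Big( c_0\,\partial_t+\sum_i c_i\,e^{-t}V_i\Big)
=Qc_0+\partial_tc_0+e^{-t}\sum_i V_ic_i .
\end{equation}
For a function $\psi$ on $G$ we write $\nabla\psi=(V_i\psi)$,
$\nabla^2\psi=(V_iV_j\psi)$ and $\Delta\psi=\sum V_i^2\psi$. All the
norms in this section are taken on $G$, and $C$ denotes constants
which depend only on $X$.

We will need two known facts. The first is the estimate
\begin{equation}\label{CZ}
\|\nabla^2\psi\|_s\leq C_s\|\Delta\psi\|_s ,\qquad
\psi\in C_0^{\infty}(G),\quad 1<s<\infty .
\end{equation}
It is proved in \cite{Folland} with an extra term $\|\psi\|_s$ on the
right, which is removed by using the dilations
$(x,z)\mapsto(Rx,R^2z)$. The second is the following.

\vspace{.2cm}

{\bf Theorem} (\cite{JL, IMV, CLZ}){\bf :} The constant $Y(G)$ is the
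value of the quotient $\|\nabla\psi\|_2^2/\|\psi\|_q^2$ at
$\psi_0=\big( (1+|x|^2)^2+4|z|^2\big)^{-(Q-2)/4}$.

\vspace{.2cm}

Let us check that this gives (\ref{Y}). On functions of $|x|$ and $z$
one has $\Delta=\Delta_x+|x|^2\Delta_z$, and it follows that
$-\Delta\psi_0=m(Q-2)\psi_0^{q-1}$. Integrating first in $z$ and then
in $x$,
$$\int_G\psi_0^q=2^{-k}\,\pi^{\frac{m+k}{2}}\,
\frac{\Gamma(\frac{m+k}{2})}{\Gamma(m+k)}=2^{-Q}\omega .$$
So $Y(G)=m(Q-2)(2^{-Q}\omega)^{2/Q}$, as stated.

\vspace{.3cm}

The plan of the proof is the following. We replace each vertical slice
of $U$ by a half-line, which turns $U$ into the region under a graph
over $G$. Lemma 2.1 says that little volume is lost in this step. For
a graph of small slope, the area minus $Q$ times the volume is close
to a horizontal Dirichlet integral, and this is how $Y(G)$ enters.
Since we have no bound on the slope, in Lemma 2.2 we prove a dual form
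of this relation directly for $U$.

\vspace{.3cm}

{\it Proof of Theorem 1.1 :}
Put $\gamma=(Q-2)/2$, so that $\gamma q=Q$, and
$$\delta=\Vol(\partial U)-Qv,\qquad W=(Qv)^{1/q}.$$
For $y\in G$ let $U_y=\{t:(y,t)\in U\}$. The {\it symmetrization}
$U^s$ is the set whose slice over $y$ is the lower half-line with the
same $e^{\gamma t}dt$-measure as $U_y$. That is,
$$U^s=\{(y,t):e^{\gamma t}<w(y)\},\qquad
w(y)=\gamma\int_{U_y}e^{\gamma t}\,dt .$$
The function $w$ is bounded and has compact support, and
$Q\Vol(U^s)=\|w\|_q^q$.

\begin{Lemma}
We have $\delta\geq0$ and $\|w\|_q\geq W-\delta^{1/q}$.
\end{Lemma}

\begin{proof}
Let $G'$ be the projection of $U$ to $G$. By Sard's theorem, for
almost every $y\in G'$ the slice $U_y$ is a finite union of intervals
with endpoints $t_1>t_2>\dots>t_{2j}$. If $\nu$ is the unit normal of
$\partial U$, the density $e^{Qt}dy$ on $\partial U$ is
$|\la\nu,\partial_t\ra|$ times the area element. Thus
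$$\Vol(\partial U)\geq\int_{G'}\sum_i e^{Qt_i}\,dy ,\qquad
Qv=\int_{G'}\sum_i(-1)^{i+1}e^{Qt_i}\,dy .$$
It follows that $\delta\geq\int_{G'}e^{Qt_2}dy$ and
$W^q\leq\int_{G'}e^{Qt_1}dy$. As $(t_2,t_1)\subset U_y$, we have
$e^{\gamma t_1}\leq w+e^{\gamma t_2}$. Now apply the triangle
inequality in $L^q(G')$.
\end{proof}

\begin{Lemma}
For every $\psi\in C_0^{\infty}(G)$,
$$\delta\ \geq\ -\frac1\gamma\int_G w\,\Delta\psi
-\frac12\int_G|\nabla\psi|^2
-C\int_G|\nabla^2\psi|\,|\nabla\psi|^{2/q}.$$
\end{Lemma}

\begin{proof}
Let $\eta_i=-e^{-Qt/2}V_i\psi$ and $\zeta=(1+|\eta|^2)^{-1/2}$. The
vector field
$$Z=Z_0+Z_1,\qquad Z_0=\zeta\,\partial_t,\qquad
Z_1=\zeta\sum_i\eta_i\,e^{-t}V_i$$
is smooth and has unit length. So
$\Vol(\partial U)\geq\int_U\dv Z$.

We first consider $Z_0$. Since
$\partial_t\zeta=\frac Q2(\zeta-\zeta^3)$, formula (\ref{div}) gives
$$Q-\dv Z_0=e^{-Qt}\,\partial_t\big( e^{Qt}(1-\zeta)\big)
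=\frac Q2(1-\zeta)^2(2+\zeta)\geq0 .$$
The function $e^{Qt}(1-\zeta)$ tends to $0$ as $t\to-\infty$ and to
$\frac12|\nabla\psi|^2$ as $t\to+\infty$. Therefore
\begin{equation}\label{Z0}
Qv-\int_U\dv Z_0\ \leq\ \int_X(Q-\dv Z_0)
=\frac12\int_G|\nabla\psi|^2 .
\end{equation}

For $Z_1$ formula (\ref{div}) gives
$$e^{Qt}\dv Z_1=e^{\gamma t}\Big( -\zeta\,\Delta\psi
+\zeta^3\sum_{i,j}\eta_i\eta_j\,V_iV_j\psi\Big) .$$
Both $1-\zeta$ and $\zeta^3|\eta|^2$ are at most
$\min\{1,|\eta|^2\}$, so
$$e^{Qt}\dv Z_1\ \geq\ -e^{\gamma t}\Delta\psi
-C\,e^{\gamma t}\min\{1,|\eta|^2\}\,|\nabla^2\psi| .$$
We integrate the first term over $U_y$ and the second over the whole
line, where
$$\int_{\re}e^{\gamma t}\min\{1,e^{-Qt}|\nabla\psi|^2\}\,dt
=\Big(\frac1\gamma+\frac1{Q-\gamma}\Big)|\nabla\psi|^{2/q}.$$
The result is
$$\int_U\dv Z_1\ \geq\ -\frac1\gamma\int_Gw\,\Delta\psi
-C\int_G|\nabla^2\psi|\,|\nabla\psi|^{2/q},$$
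and together with (\ref{Z0}) this proves the lemma.
\end{proof}

Let $q'$ be the exponent conjugate to $q$ and let $f=-\Delta\psi$.
From $\|\nabla\psi\|_2^2=\int f\psi\leq\|f\|_{q'}\|\psi\|_q$ and the
definition of $Y(G)$ we get
$\|\nabla\psi\|_2^2\leq\|f\|_{q'}^2/Y(G)$. By H\"older's inequality
the last integral in Lemma 2.2 is at most
$\|\nabla^2\psi\|_{q'}\|\nabla\psi\|_2^{2/q}$. Using (\ref{CZ}) we
conclude that
\begin{equation}\label{dual}
\delta\ \geq\ \frac1\gamma\int_Gwf-\frac{\|f\|_{q'}^2}{2\,Y(G)}
-C\,\|f\|_{q'}^{1+2/q}.
\end{equation}

This inequality extends to all $f\in L^{q'}(G)$, because
$\Delta(C_0^{\infty}(G))$ is dense in that space. Indeed, suppose that
$u\in L^q(G)$ annihilates it. Then $\Delta u=0$, and $u$ is smooth by
hypoellipticity. Let $\chi_R$ be the dilates of a cut-off function, so
that $|\nabla\chi_R|\leq C/R$. Testing the equation with
$\chi_R^2|u|^{q-2}u$ gives
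$\int\chi_R^2|u|^{q-2}|\nabla u|^2\leq CR^{-2}\|u\|_q^q$. Letting
$R\to\infty$ we see that $u$ is constant, and so $u=0$.

In (\ref{dual}) we take for $f$ the positive multiple of $w^{q-1}$
with $\|f\|_{q'}=Y(G)W/\gamma$. Set
$$\Lambda=\frac{Y(G)}{2\gamma^2}=\frac{2\,Y(G)}{(Q-2)^2}.$$
Then by Lemma 2.1
$$\delta\ \geq\ 2\Lambda W\|w\|_q-\Lambda W^2-CW^{1+2/q}
\ \geq\ \Lambda W^2-2\Lambda W\delta^{1/q}-CW^{1+2/q}.$$
Either $\delta\geq\Lambda W^2$ or else $\delta^{1/q}\leq CW^{2/q}$. In
both cases
$$\delta\geq\Lambda W^2-CW^{1+2/q}.$$
Since $W^2=(Qv)^{1-2/Q}$ and $1+2/q=2(1-1/Q)$, this is the inequality
of the theorem.

\QED

\section{Isoperimetric regions in $\K H^n$}

We first collect what we need about the curvature tensor $R$ of $X$.
It is parallel, and the isometry group is transitive on unit tangent
vectors. Each unit vector $e$ lies in a unique $\K$-line of the
tangent space, of real dimension $k+1$. If $\Pi_e$ is the orthogonal
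projection onto this line, then
\begin{equation}\label{jac}
R(\cdot,e)e=-\Id-3\,\Pi_e+4\,e\otimes e .
\end{equation}
So an orthonormal pair has sectional curvature
$K(e,f)=-1-3|\Pi_ef|^2$, and the Ricci curvature is $-(m+4k)$.

By (\ref{jac}), $\Pi_e$ is the restriction to unit vectors of a
quadratic function of $e$. Hence there is a linear operator $T$ on the
symmetric endomorphisms of the tangent space such that
$T(e\otimes e)=\Pi_e$. Also by (\ref{jac}), $|\Pi_ef|=|\Pi_fe|$ for
all unit vectors $e,f$. If $f_0,\dots,f_k$ is an orthonormal basis of
the line through $f$, we deduce that
$$\la\Pi_e,\Pi_f\ra=\sum_l|\Pi_ef_l|^2=\sum_l|\Pi_{f_l}e|^2
=(k+1)\,\la\Pi_e,f\otimes f\ra .$$
By linearity $\la TL,TL'\ra=(k+1)\la TL,L'\ra$ for all symmetric
$L,L'$. Thus {\it $T$ is self-adjoint and non-negative}. Moreover
\begin{equation}\label{T}
T(\Id)=(k+1)\Id,\qquad T(\Pi_e)=(k+1)\Pi_e .
\end{equation}
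The first identity follows from self-adjointness, and the second by
summing over a basis of the line.

For a hypersurface $\Sigma$ with unit normal $\nu$ let $A$ be the
shape operator, $Ae=\nabla_e\nu$, extended by $A\nu=0$. Its trace $H$
is the mean curvature. For $r>0$ we define along $\Sigma$
$$A_r=\coth r\ (\Id-\nu\otimes\nu)+\tanh r\ (\Pi_\nu-\nu\otimes\nu).$$
The geodesic sphere of radius $r$, with its outward normal, has
$A=A_r$. A direct computation gives
\begin{equation}\label{ric}
|A_r|^2-(m+4k)=\frac{m+k}{\sinh^2r}-\frac{k}{\cosh^2r}=-h'(r).
\end{equation}
In particular $h$ is a decreasing diffeomorphism from $(0,\infty)$ to
$(Q,\infty)$.

From geometric measure theory we use the following facts. See
\cite{RitoreBook} for existence and boundedness, which hold because
$X$ is homogeneous, \cite{Ritore} for continuity, \cite{MorganReg} for
regularity and \cite[Lemma 3.1]{MR} for the cut-off functions.

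\vspace{.2cm}

{\bf Theorem:} The function $I$ is continuous and isoperimetric
regions exist for every volume. Each of them is, up to a null set, a
bounded open set $U$. Its boundary is the closure of a smooth
hypersurface $\Sigma$ of constant mean curvature. The singular set
$\partial U-\Sigma$ is closed and has Hausdorff dimension at most
$\dim X-8$, and a point at which a tangent cone lies in a half-space
is regular. There are $\varphi_j\in C_0^{\infty}(\Sigma)$ with
$0\leq\varphi_j\leq1$, $\varphi_j\to1$ almost everywhere and
$\int_\Sigma|\nabla\varphi_j|^2\to0$.

\vspace{.2cm}

We orient $\Sigma$ by the outward normal. The smallest closed ball
with a given center which contains $U$ touches $\partial U$ at a
regular point. Comparing mean curvatures there shows that $H>Q$. So
$H=h(r)$ for a unique $r>0$.

\vspace{.3cm}

The proof goes as follows. Moving $\Sigma$ in the normal direction
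bounds $I''$ from above in terms of $\int_\Sigma|A|^2$, as in
\cite{BP, MJ, Bayle}. One usually continues with
$|A|^2\geq H^2/\dim\Sigma$, which is not sharp here. Lemma 3.1 gives a
sharp substitute, valid up to a divergence. (For $\K=\co$ the
corresponding integral identity is K. Yano's formula \cite{Yano} for
the vector field $J\nu$.) It yields a monotone quantity, whose limit
is controlled by Theorem 1.1. Concavity and behavior at infinity are
combined in a similar way in \cite{APPS} for non-negative Ricci
curvature. The last step integrates a bound on the mean curvature, as
in \cite{Kleiner}.

\vspace{.3cm}

{\it Proof of Theorem 1.2 :}
We start with a local computation.

\begin{Lemma}
Let $\Sigma\subset X$ be a smooth hypersurface of constant mean
curvature $h(r)$ and let $B=A-A_r$. There are a number
$\mu=\mu(r)\in(0,1)$ and a smooth tangent vector field $\xi$ on
$\Sigma$, with $|\xi|\leq C|A|$, such that
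$$|A|^2+\mu\,\dv_\Sigma\xi\ \geq\ |A_r|^2+(1-\mu)\,|B|^2 .$$
\end{Lemma}

\begin{proof}
In an orthonormal frame $e_i$ of $\Sigma$ let
$S_{ijl}=\la R(e_i,e_j)\nu,e_l\ra$ and define
$$\xi_i=\frac13\sum_{j,l}S_{ijl}A_{jl}.$$
The Codazzi equation reads $S_{ijl}=\nabla_iA_{jl}-\nabla_jA_{il}$,
and so
$$\sum_{i,j,l}S_{ijl}\nabla_iA_{jl}=\frac12|S|^2 .$$
Since $R$ is parallel,
$$\sum_i\nabla_iS_{ijl}=-H\la R(\nu,e_j)\nu,e_l\ra
-\la R(Ae_j,\nu)\nu,e_l\ra+\sum_i\la R(e_i,e_j)Ae_i,e_l\ra .$$
At a given point choose the frame so that $Ae_i=\kappa_ie_i$. The last
two formulas give
\begin{align*}
\dv_\Sigma\xi&=\frac16|S|^2+\frac13\sum_{i\neq j}\kappa_i\kappa_j
\big( K(\nu,e_j)-K(e_i,e_j)\big)\\
&=\frac16|S|^2+\sum_{i\neq j}\kappa_i\kappa_j
\big( |\Pi_{e_i}e_j|^2-|\Pi_\nu e_j|^2\big) .
\end{align*}
In invariant terms,
\begin{equation}\label{id}
\dv_\Sigma\xi=\frac16|S|^2+\la TA,A\ra-|A|^2
-H\la A,\Pi_\nu\ra+\la A^2,\Pi_\nu\ra .
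\end{equation}
By transitivity on unit vectors, $|S|^2$ is a constant which depends
only on $X$. For the same reason, the number obtained by putting
$A=A_r$ in the right hand side of (\ref{id}) depends only on $r$.
Integrating (\ref{id}) over a geodesic sphere of radius $r$, we see
that this number is zero.

Now substitute $A=A_r+B$, and note that $B$ is trace-free and
$B\nu=0$. Write $\lambda=\coth r$, $\tau=\tanh r$ and
$\beta=\la B,\Pi_\nu\ra$. By (\ref{T}) we have
$TA_r=(k+1)\lambda\Id+(k\tau-\lambda)\Pi_\nu$. Therefore
$$\la A_r,B\ra=\tau\beta,\qquad \la TA_r,B\ra=(k\tau-\lambda)\beta,$$
$$\la A_rB+BA_r,\Pi_\nu\ra=2(\lambda+\tau)\beta ,$$
and (\ref{id}) becomes
\begin{align*}
\dv_\Sigma\xi&=-(H-2k\tau)\beta+\la TB,B\ra+\la B^2,\Pi_\nu\ra-|B|^2\\
&\geq-(H-2k\tau)\beta-|B|^2 .
\end{align*}
On the other hand $|A|^2=|A_r|^2+2\tau\beta+|B|^2$. The terms in
$\beta$ cancel if we take
$$\mu=\frac{2\tau}{H-2k\tau}.$$
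Finally $H-2k\tau=(m+k)\lambda-k\tau>m\geq2>2\tau$, so $0<\mu<1$.
\end{proof}

\begin{Lemma}
Let $U$ be an isoperimetric region of volume $v$, whose regular
boundary $\Sigma$ has mean curvature $h(r)$. There are smooth
functions $f_j\geq I$, each defined near $v$, such that $f_j(v)=I(v)$,
$f_j'(v)=h(r)$ and
$$\limsup_{j\to\infty}f_j''(v)\ \leq\ \frac{h'(r)}{I(v)}
-\frac{1-\mu}{2\,I(v)^2}\int_\Sigma|B|^2 .$$
\end{Lemma}

\begin{proof}
Move $\Sigma$ with normal velocity $\varphi_j$. The enclosed volume
changes at the rate $\int\varphi_j>0$, so it can be used as the
parameter. Let $f_j$ be the area as a function of the volume. Then
$f_j\geq I$, with equality at $v$, and $f_j'(v)=h(r)$. By the second
variation formula \cite{BCE},
$$\Big(\int_\Sigma\varphi_j\Big)^2f_j''(v)=\int_\Sigma
|\nabla\varphi_j|^2-\big( |A|^2-(m+4k)\big)\varphi_j^2 .$$
We multiply the inequality of Lemma 3.1 by $\varphi_j^2$ and integrate
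by parts. As $|\xi|\leq C(|A_r|+|B|)$, there is a constant $c$,
independent of $j$, such that
$$\mu\int_\Sigma\varphi_j^2\dv_\Sigma\xi\ \leq\
\frac{1-\mu}{2}\int_\Sigma\varphi_j^2|B|^2
+c\int_\Sigma\big( |\nabla\varphi_j|+|\nabla\varphi_j|^2\big) .$$
The last integral tends to zero. Using (\ref{ric}) we get
$$\Big(\int_\Sigma\varphi_j\Big)^2f_j''(v)\ \leq\
h'(r)\int_\Sigma\varphi_j^2
-\frac{1-\mu}{2}\int_\Sigma\varphi_j^2|B|^2+o(1).$$
Both $\int\varphi_j$ and $\int\varphi_j^2$ tend to $I(v)$, and Fatou's
lemma completes the proof.
\end{proof}

Since $h'<0$, Lemma 3.2 shows that the difference of $I$ and an affine
function never has a local minimum. So $I$ is concave. The lemma also
shows that the left derivative of $I$ is everywhere greater than $Q$.
By concavity the same is true of the right derivative $I'_+$, and in
particular $I(v)\geq Qv$. We can then define a non-decreasing function
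$r(v)$ by
$$I'_+(v)=h(r(v)).$$

\begin{Lemma}
For every $v>0$ we have $a(r(v))\leq I(v)$.
\end{Lemma}

\begin{proof}
The monotone function $I'_+$ is differentiable almost everywhere. At a
point where it is, $I$ has a second order Taylor expansion, and Lemma
3.2 gives $h'(r)\,r'\leq h'(r)/I$. This means that $r'\geq1/I$, and so
$$\frac{d}{dv}\log a(r(v))=h(r)\,r'\ \geq\ \frac{I'}{I}$$
almost everywhere. The function $\log a(r(v))$ is non-decreasing, so
its increments are at least the integrals of its derivative. The
function $\log I$ is locally Lipschitz. It follows that
$a(r(v))/I(v)$ is non-decreasing.

Suppose the lemma fails. Then there is $\theta>1$ such that
$a(r(v))\geq\theta I(v)\geq\theta Qv$ for all large $v$. As
$r\to\infty$ we have $a(r)\sim\omega(e^r/2)^Q$ and
$h(r)-Q\sim2m\,e^{-2r}$, that is,
$$h(r)-Q\ \sim\ \frac m2\Big(\frac{\omega}{a(r)}\Big)^{2/Q}.$$
Hence
$$I'_+(v)-Q\ \leq\ (1+o(1))\,\frac m2
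\Big(\frac{\omega}{\theta Qv}\Big)^{2/Q}\qquad (v\to\infty).$$
Integrating, and recalling that $Q>2$, we obtain
$$\limsup_{v\to\infty}\frac{I(v)-Qv}{(Qv)^{1-2/Q}}\ \leq\
\theta^{-2/Q}\,\frac{m\,\omega^{2/Q}}{2(Q-2)} .$$
But isoperimetric regions can be approximated in volume and perimeter
by smooth bounded sets. So Theorem 1.1 and (\ref{Y}) give
$$\liminf_{v\to\infty}\frac{I(v)-Qv}{(Qv)^{1-2/Q}}\ \geq\
\frac{2\,Y(G)}{(Q-2)^2}=\frac{m\,\omega^{2/Q}}{2(Q-2)} ,$$
which is a contradiction.
\end{proof}

Let $\rho(v)$ be defined by $a(\rho(v))=I(v)$. It is locally
Lipschitz, and $\rho\geq r$ by Lemma 3.3. Since $a'=ha$ and $h$ is
decreasing, we have almost everywhere
$$\frac{d}{dv}\,b(\rho(v))=a(\rho)\,\rho'=\frac{I'}{h(\rho)}
=\frac{h(r)}{h(\rho)}\geq1 .$$
So $b(\rho(v))\geq v$, which says that $I(v)\geq a(b^{-1}(v))$.
Geodesic balls give the opposite inequality. Thus $I(b(r))=a(r)$ for
every $r>0$.

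It remains to study the case of equality. Let $U$ be an isoperimetric
region of volume $v=b(r)$, with regular boundary $\Sigma$. We now know
that $I$ is smooth, with $I'(v)=h(r)$ and $I''(v)=h'(r)/I(v)$. In
Lemma 3.2 we must have $f_j'(v)=I'(v)$ and $f_j''(v)\geq I''(v)$. So
$\Sigma$ has mean curvature $h(r)$ and $A=A_r$ at all its points.

The principal curvatures are then $\coth r$ and $2\coth2r$, on the
eigenspaces of $R(\cdot,\nu)\nu$ for $-1$ and $-4$ respectively. Along
an inward normal geodesic, the corresponding Jacobi fields are
parallel fields multiplied by
$$\cosh s-\coth r\,\sinh s\qquad\mbox{and}\qquad
\cosh2s-\coth2r\,\sinh2s .$$
They all vanish at $s=r$, so the map $x\mapsto\exp_x(-r\nu)$ is
locally constant on $\Sigma$. Consequently a component $\Sigma_1$ of
$\Sigma$ is an open subset of a geodesic sphere of radius $r$. It is
also closed in the complement of the singular set in this sphere. By
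the bound on the dimension of the singular set, this complement is
connected and has full measure. So $\Sigma_1$ has area $a(r)=I(v)$,
and there are no other components. Then $\partial U$ is the sphere and
$U$ is the ball it encloses. Theorem 1.2 is proved.

\QED

{\it Proof of Corollary 1.3 :}
Let $\sigma(t)=\Vol(\{f>t\})$. The coarea formula and the
Cauchy--Schwarz inequality on the level sets give
$$\int_X|\nabla f|^2\ \geq\ \int_0^{\max f}
\frac{\Vol(\{f=t\})^2}{-\sigma'(t)}\,dt\ \geq\
\int_0^{\max f}\frac{I(\sigma(t))^2}{-\sigma'(t)}\,dt .$$
For $f_*$ the first inequality is an equality because $f_*$ is radial,
and the second is an equality by Theorem 1.2. Since $f$ and $f_*$ have
the same $L^2$-norm, the statement about eigenvalues follows from the
Rayleigh quotient.

\QED

{\it Proof of Corollary 1.4 :}
We follow the argument of \cite{Kulikov}. Here $\Delta$ is the
Laplacian of $\co H^n$. If $r$ is the distance to the origin, then
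$u_0=\cosh^{-2\alpha}r$ and $\Delta\log\cosh r=2n$. So
$\Delta\log u=-4n\alpha$ wherever $u>0$. The integrability of $u$
implies that it tends to zero at infinity \cite[Chapter 2]{Zhu}.

Let $\sigma(t)=\Vol(\{u>t\})$, and define $\sigma_0$ in the same way
from $u_0$. At a regular value $t\in(0,\max u)$ the divergence theorem
gives $\int_{\{u=t\}}|\nabla u|=4n\alpha\,t\,\sigma(t)$. By the
Cauchy--Schwarz inequality,
$$I(\sigma(t))^2\ \leq\ -4n\alpha\,t\,\sigma(t)\,\sigma'(t).$$
As $\sigma$ is monotone, it follows that
$$\log t+\int_1^{\sigma(t)}\frac{4n\alpha\,s}{I(s)^2}\,ds$$
is non-increasing on $(0,\max u)$. By Theorem 1.2 the same expression
for $\sigma_0$ is constant on $(0,1)$.

Thus if $\sigma\leq\sigma_0$ at a point of $(0,1)$, the same holds at
all larger values of $t$. There is such a point, since
$\int\sigma=\int\sigma_0$. Let $t_0$ be the infimum of these points
and let $\Phi'$ denote the right derivative. Then
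$$\int\Phi(u)\ dvol-\int\Phi(u_0)\ dvol=\int_0^{\infty}
\big(\Phi'(t)-\Phi'(t_0)\big)\big(\sigma(t)-\sigma_0(t)\big)\,dt
\ \leq\ 0 .$$

\QED

\end{document}
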